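\documentclass{article}

\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\bprf}{\noindent{\bf Proof}.\hspace{2mm}}
\newcommand{\eprf}{\hspace*{\fill} $\Box$\medskip}

\newcommand{\alp}{\alpha}
\newcommand{\bet}{\beta}
\newcommand{\gam}{\gamma}
\newcommand{\del}{\delta}
\newcommand{\kap}{\kappa}
\newcommand{\sig}{\sigma}
\newcommand{\ome}{\omega}
\newcommand{\vphi}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\rst}{\!\upharpoonright\!}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bb}{\mathfrak{b}}

\title{Suslin's hypothesis at inaccessible cardinals without indescribability}
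\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Relative to a supercompact cardinal, it is consistent that there is a proper class of Mahlo cardinals, no cardinal is weakly compact, and no inaccessible cardinal $\kap$ carries a $\kap$-Suslin tree. In particular Suslin's hypothesis can hold at the least inaccessible cardinal. It can also hold, together with stationary reflection, at an inaccessible cardinal which is not $\Pi^{1}_{1}$-indescribable.
\end{abstract}

\section{Introduction}\label{sect:intro}

T. Arai's proof-theoretic analyses \cite{AraiK,AraiII} of second-order indescribable cardinals approximate them from below by iterated Mahlo operations. They are carried out under $V=L$, and the first of them rests on a theorem of R. Jensen which turns $\Pi^{1}_{1}$-indescribability into combinatorics. We ask what is left of that theorem when $V=L$ is dropped, and settle the case of Suslin trees, cf. Theorems \ref{thm:1} and \ref{thm:2}.

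Throughout, `inaccessible' means strongly inaccessible. A cardinal is \textit{weakly compact} iff it is $\Pi^{1}_{1}$-indescribable. The lowest Mahlo operation is given by
\[
\alp\in M_{0}(A):\Leftrightarrow \alp \mbox{ is inaccessible and } A\cap\alp \mbox{ is stationary in } \alp .
\]
Inaccessible cardinals are \textit{$0$-Mahlo}, and $M_{0}$ applied to the class of $n$-Mahlo cardinals yields the \textit{$(n+1)$-Mahlo} cardinals. A \textit{$\kap$-Suslin tree} is a tree of size $\kap$ with neither a chain nor an antichain of size $\kap$. \textit{Suslin's hypothesis at $\kap$} says that there is no such tree.

\begin{theorem}\label{th:Jensen}{\rm (R. Jensen \cite{Jensen})}
Assume $V=L$. The following are equivalent for a regular uncountable cardinal $\kap$.
\begin{enumerate}
\item $\kap$ is weakly compact.
\item Each stationary $A\subset\kap$ is stationary in some $\alp<\kap$ of uncountable cofinality.
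\item There is no $\kap$-Suslin tree.
\end{enumerate}
\end{theorem}

J. Bagaria, M. Magidor and H. Sakai \cite{BMS} extended the equivalence of (1) and (2) to $\Pi^{1}_{n}$-indescribability. In {\sf ZFC}, (1) implies (2) and (3). K. Kunen \cite{Kunen} showed that an inaccessible cardinal can satisfy (2) without (1), but in his model the failure of (1) is witnessed by a Suslin tree. Whether (3) implies (1) for inaccessible cardinals is an old question, which to our knowledge has remained open. For constructions of Suslin trees from guessing principles, cf. A. M. Brodsky and A. Rinot \cite{BR}.

We answer the question negatively. For an inaccessible $\kap$, (3) does not even imply that there is a smaller weakly inaccessible cardinal. Moreover (2) and (3) together do not imply (1). The proof has two parts.

First we isolate a property of a club $C\subset\kap$, which we call \textit{bounding}. It says that for any sequence of functions on the initial segments of $C$, taken from a certain product, a single function eventually dominates almost all of them. A bounding club lets us build an antichain of size $\kap$ in a normal tree without getting stuck at limit stages. The property is a strong failure of guessing on products. It is related to the failure of the approximating diamond principles of O. Ben-Neria and J. Zhang \cite{BZ}, which is the closest earlier work known to us.

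Second we show that the club added by a Radin forcing \cite{Radin,Gitik} is bounding if the measure sequence is shorter than the unbounding number $\bb_{\kap}$. The idea of making a measure sequence too short to guess is due to W. H. Woodin, who used one shorter than $2^{\kap}$ to refute $\diamondsuit_{\kap}$. Ben-Neria \cite{BN} combined Woodin's argument with stationary reflection, and Lemma \ref{lem:reflect} is a version of his reflection theorem. To reach the least inaccessible cardinal we interleave L\'evy collapses, guided by a supercompact embedding in the manner of M. Foreman and Woodin \cite{FW}. The preservation of regularity goes back to W. Mitchell \cite{Mitchell}. Since our forcing differs in its details from the published ones, we prove all the properties we need.

The method uses $2^{\kap}>\kap^{+}$. We do not decide whether the conclusions are compatible with {\sf GCH}, nor do we determine their exact consistency strength.
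\\

The paper is arranged as follows. Section \ref{sect:club} draws the consequences of a bounding club in {\sf ZFC}. Measure sequences are constructed in section \ref{sect:ms}, and the forcing is analyzed in section \ref{sect:forcing}. Section \ref{sect:thm} puts the pieces together.

\section{Bounding clubs for inaccessible cardinals}\label{sect:club}

In this section we prove that an inaccessible cardinal with a bounding club carries no Suslin tree and is not weakly compact.

\begin{definition}\label{df:bounding}
{\rm Let $C$ be a closed unbounded set of infinite ordinals in a limit ordinal $\alp$.
\begin{enumerate}
\item $C'$ is the set of limit points of $C$ below $\alp$. For $\gam\in C$ and $\bet\in C'\cup\{\alp\}$ put
\[
\gam^{*}:=\min(C\setminus(\gam+1)),\qquad \Pi_{\bet}:=\prod_{\gam\in C\cap\bet}\gam^{*}.
\]
\item For $f\in\Pi_{\bet}$ and a function $g$ whose domain contains $C\cap\bet$, $f<^{*}g$ means that $f(\gam)<g(\gam)$ for all sufficiently large $\gam\in C\cap\bet$.
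\item Let $f_{\del}\in\Pi_{\del}$ for $\del\in C'\cap\bet$. A \textit{bound} for $\la f_{\del}:\del\in C'\cap\bet\ra$ is a $g\in\Pi_{\bet}$ such that, for some $\xi<\bet$, $f_{\del}<^{*}g$ holds for all $\del\in C'\cap(\xi,\bet)$.
\item $C$ is \textit{bounding} iff $\gam^{*}$ is a regular cardinal above $2^{|\gam|}$ for each $\gam\in C$, and every sequence $\la f_{\del}:\del\in C'\ra$ with $f_{\del}\in\Pi_{\del}$ has a bound in $\Pi_{\alp}$.
\end{enumerate}}
\end{definition}

\begin{lemma}\label{lem:suslin}
If an inaccessible cardinal $\alp$ has a bounding club, then there is no $\alp$-Suslin tree.
\end{lemma}
\bprf
Let $C$ be bounding, and suppose that $T$ is an $\alp$-Suslin tree. As usual we may assume that $T$ is normal. That is, each node has at least two immediate successors and has extensions on all higher levels below $\alp$, and a node on a limit level is determined by its predecessors. Write $T_{\xi}$ for the $\xi$th level, and $x\rst\xi$ for the predecessor of $x$ on that level.

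The levels have size less than $\alp$. So there is a club $D\subset C'$ of cardinals $\gam$ with $|T_{<\gam}|\leq\gam$. Then
\begin{equation}\label{eq:width}
|T_{\leq\gam}|\leq 2^{\gam}<\gam^{*}\qquad(\gam\in D).
\end{equation}
For each node $x$ and each $\xi<\alp$ above its height, fix $e(x,\xi)\in T_{\xi}$ above $x$. For $\gam\in D$, $x\in T_{\gam}$ and $\xi<\gam^{*}$, let $a(x,\xi)$ be an immediate successor of $e(x,\gam^{*})\rst(\gam+\xi)$ which is not below $e(x,\gam^{*})$. For a fixed $x$ the nodes $a(x,\xi)$ are pairwise incomparable, and their heights lie between $\gam$ and $\gam^{*}$.

For $\bet\in C'$ and $\gam\in D\cap\bet$ put
\begin{equation}\label{eq:fbeta}
f_{\bet}(\gam):=\sup\{\xi<\gam^{*}:\exists x\in T_{\gam}\,\exists y\in T_{\leq\gam}\,[a(x,\xi)<_{T}e(y,\bet)]\},
\end{equation}
and put $f_{\bet}(\gam):=0$ for the other $\gam\in C\cap\bet$. Each pair $(x,y)$ contributes at most one $\xi$. Hence $f_{\bet}\in\Pi_{\bet}$ by (\ref{eq:width}) and the regularity of $\gam^{*}$. Let $g$ be a bound. After deleting an initial segment of $D$, we have $f_{\bet}<^{*}g$ for all $\bet\in D$.

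By recursion on $\bet\in D$ we choose $x_{\bet}\in T_{\bet}$, and set $a_{\bet}:=a(x_{\bet},g(\bet))$, so that
\begin{equation}\label{eq:free}
\forall\gam\in D\cap\bet\,(a_{\gam}\not<_{T}x_{\bet}).
\end{equation}
The first node is arbitrary. If $\del\in D\cap\bet$ and $x_{\bet}$ is chosen above $x_{\del}$, then (\ref{eq:free}) is automatic for $\gam<\del$, because $a_{\gam}$ has height less than $\gam^{*}<\del$.
\\

\noindent
{\bf Case 1}. $D\cap\bet$ has a largest element $\del$. Let $x_{\bet}:=e(e(x_{\del},\del^{*}),\bet)$. The node $a_{\del}$ is not below $e(x_{\del},\del^{*})$, and so not below $x_{\bet}$.
\\

\noindent
{\bf Case 2}. $\bet$ is a limit point of $D$. Pick $\del\in D\cap\bet$ such that $f_{\bet}(\gam)<g(\gam)$ for all $\gam\in D\cap[\del,\bet)$, and let $x_{\bet}:=e(x_{\del},\bet)$. If $a_{\gam}<_{T}x_{\bet}$ for such a $\gam$, then (\ref{eq:fbeta}) with $x=x_{\gam}$ and $y=x_{\del}$ gives $g(\gam)\leq f_{\bet}(\gam)$, which is impossible.
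\\

For $\gam<\bet$ in $D$, $a_{\bet}$ is above $x_{\bet}$ and $a_{\gam}$ has height less than $\bet$. By (\ref{eq:free}) the nodes $a_{\bet}$ form an antichain of size $\alp$, a contradiction.
\eprf

The next lemma parallels the result of \cite{BZ} that approximating diamonds hold at weakly compact cardinals.

\begin{lemma}\label{lem:notwc}
An inaccessible cardinal $\alp$ with a bounding club is not weakly compact.
\end{lemma}
\bprf
Let $C$ be bounding. By recursion on $\bet\in C'$, let $f_{\bet}\in\Pi_{\bet}$ be a bound for $\la f_{\del}:\del\in C'\cap\bet\ra$ if there is one, and the zero function otherwise. As $\cf(\alp)>\ome$, the relation $<^{*}$ is wellfounded on $\Pi_{\alp}$. So the whole sequence has a bound $g$ such that no bound $g'$ satisfies $g'<^{*}g$. This is a $\Pi^{1}_{1}$-statement over $V_{\alp}$ about $C$, $g$ and the sequence.

If $\alp$ were weakly compact, the statement would reflect to arbitrarily large inaccessible $\bet\in C'$. For a large such $\bet$, $f_{\bet}$ is a bound for $\la f_{\del}:\del\in C'\cap\bet\ra$, and $f_{\bet}<^{*}g\rst\bet$. This contradicts the reflected statement.
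\eprf

\section{Measure sequences with collapsing conditions}\label{sect:ms}

In this section we define the measure sequences to be used, and obtain a long one from a supercompact cardinal.

$\bb_{\alp}$ is the least size of a family of functions $\alp\to\alp$ which is not eventually dominated by a single function. Put $\mu_{\alp}:=\alp^{+4}$. The L\'evy collapse $\Col(\mu,{<}\alp)$ is ordered by reverse inclusion. For a regular $\mu$ and inaccessible cardinals $\bet\leq\alp$ above $\mu$, the poset $\Col(\mu,{<}\bet)=\Col(\mu,{<}\alp)\cap V_{\bet}$ is ${<}\mu$-closed and $\bet$-c.c.

\begin{definition}\label{df:ms}
{\rm The following notions are defined by recursion on inaccessible $\alp$.
\begin{enumerate}
\item $Pt_{\alp}\subset V_{\alp}$ is the set of \textit{points} $(v,r)$, where $v$ is a measure sequence on some $\kap_{v}<\alp$ and $r\in\Col(\mu_{\kap_{v}},{<}\alp)$. A point $(v,r')$ \textit{extends} $(v,r)$ iff $r'\supset r$. The words \textit{open} and \textit{dense} refer to this ordering. We write $X|v:=X\cap V_{\kap_{v}}$.

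\item For $w=(\alp,\la w(\tau):\tau<lh(w)\ra)$ put $\kap_{w}:=\alp$, $w\rst\tau:=(\alp,\la w(\sig):\sig<\tau\ra)$ and
\[
F(w):=\{X\subset Pt_{\alp}:\forall\tau<lh(w)\,(X\in w(\tau))\}.
\]
Thus $\emptyset\in F(w)$ when $lh(w)=0$.

\item Such a $w$ is a \textit{measure sequence} on $\alp$ iff $\bb_{\alp}=2^{\alp}=\alp^{+3}$, $lh(w)\leq\alp^{++}$, and the following hold for each $\tau<lh(w)$.
\begin{description}
\item[(M1)] $w(\tau)$ is an $\alp$-complete ultrafilter on $Pt_{\alp}$. It contains every dense open set, and the set $\{(v,r):\kap_{v}>\xi\}$ for every $\xi<\alp$.
\item[(M2)] If $Z_{v,r}\subset V_{\kap_{v}}$ for each point $(v,r)$, then there is a $Z\subset V_{\alp}$ such that $Z_{v,r}=Z|v$ for $w(\tau)$-almost all $(v,r)$.
\item[(M3)] For $X\subset Pt_{\alp}$, $X\in F(w\rst\tau)$ iff $X|v\in F(v)$ for $w(\tau)$-almost all $(v,r)$.
\end{description}
\end{enumerate}}
\end{definition}

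For $X\subset Pt_{\alp}$ let $X^{\perp}$ be the set of points with no extension in $X$, and
\[
X^{+}:=\{(v,r)\in Pt_{\alp}:\exists\sig<lh(v)\,(X|v\in v(\sig))\}.
\]
The \textit{diagonal intersection} of sets $X_{y}\subset Pt_{\alp}$, indexed by some elements $y$ of $V_{\alp}$, is the set of $(v,r)$ which belong to $X_{y}$ for every index $y\in V_{\kap_{v}}$. It is open if each $X_{y}$ is open.

\begin{proposition}\label{prp:ms}
Let $w$ be a measure sequence and $\tau<lh(w)$.
\begin{enumerate}
\item\label{prp:ms.1} A function $f$ with $f(v,r)\in V_{\kap_{v}}$ is constant on a set in $w(\tau)$. Hence $w(\tau)$ is closed under diagonal intersections.
\item\label{prp:ms.2} If $X$ is open and $X\notin w(\tau)$, then $X^{\perp}\in w(\tau)$.
\item\label{prp:ms.3} $lh(v)=0$ for $w(0)$-almost all $(v,r)$.
\item\label{prp:ms.4} $X^{+}\in w(\tau)$ iff $X\in w(\sig)$ for some $\sig<\tau$.
\end{enumerate}
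\end{proposition}
\bprf
For \ref{prp:ms}.\ref{prp:ms.1} apply (M2) to the sets $\{f(v,r)\}$. For \ref{prp:ms}.\ref{prp:ms.2} note that $X\cup X^{\perp}$ is dense and open. For \ref{prp:ms}.\ref{prp:ms.3} and \ref{prp:ms}.\ref{prp:ms.4} apply (M3) to $\emptyset$ and to the complement of $X$, resp.
\eprf

\begin{lemma}\label{lem:u}
Suppose $\bb_{\kap}=2^{\kap}=\kap^{+3}$. Let $j:V\to M$ be an elementary embedding with critical point $\kap$ such that $M$ is closed under $2^{\kap}$-sequences. Then there are a measure sequence $u$ on $\kap$ of length $\kap^{++}$ and collapsing conditions $K_{\tau}$ such that
\begin{equation}\label{eq:u}
u(\tau)=\{X\subset Pt_{\kap}:(u\rst\tau,K_{\tau})\in j(X)\}\qquad(\tau<\kap^{++}).
\end{equation}
Moreover for each $\tau$ there is a set $Y_{\tau}$ of points $(v,r)$, membership in which depends only on $v$, such that $Y_{\tau}\in u(\sig)$ iff $\sig=\tau$.
\end{lemma}
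\bprf
Suppose that the measure sequence $u\rst\tau$ has been defined. By the closure of $M$, it belongs to $M$ and is a measure sequence there. For each dense open $X\subset Pt_{\kap}$, the set $\{q:(u\rst\tau,q)\in j(X)\}$ is dense and open in $\Col(\mu_{\kap},{<}j(\kap))^{M}$. The family of these sets is in $M$, where it has size at most $2^{\kap}<\mu_{\kap}$. Choose $K_{\tau}$ in its intersection, and define $u(\tau)$ by (\ref{eq:u}).

Then (M1) holds. (M2) and (M3) follow from $j(Z)\cap V_{\kap}=Z$ for $Z\subset V_{\kap}$. In (M2) one takes for $Z$ the value at $(u\rst\tau,K_{\tau})$ of the $j$-image of the given function. There is nothing to check at limit stages.

For the last assertion fix injections $e_{\alp}:\alp^{++}+1\to{\cal P}(\alp)$ for the inaccessible $\alp<\kap$ with $2^{\alp}=\alp^{+3}$. Let $a=j(e)_{\kap}(\tau)$ and $Y_{\tau}=\{(v,r):e_{\kap_{v}}(lh(v))=a\cap\kap_{v}\}$.
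\eprf

\section{Radin forcing for Suslin's hypothesis}\label{sect:forcing}

In this section a forcing is attached to each measure sequence, and its generic club is shown to be bounding.

\textit{Throughout the section $w$ denotes a measure sequence on $\alp$.} Stronger conditions are smaller.

\subsection{Conditions}

\begin{definition}\label{df:forcing}
{\rm Let $\mu<\alp$ be regular and uncountable.
\begin{enumerate}
\item A condition in $\R(\mu,w)$ is a finite sequence of \textit{blocks} $(q_{i},w_{i},A_{i})$, $i\leq n$, such that:
 \begin{enumerate}
 \item the $w_{i}$ are measure sequences, $\mu<\kap_{w_{0}}<\cdots<\kap_{w_{n}}$ and $w_{n}=w$;
 \item $A_{i}\in F(w_{i})$ is open in $Pt_{\kap_{w_{i}}}$;
 \item $q_{0}\in\Col(\mu,{<}\kap_{w_{0}})$ and $q_{i+1}\in\Col(\mu_{\kap_{w_{i}}},{<}\kap_{w_{i+1}})$.
 \end{enumerate}

\item $p'\leq p$ iff $p'$ results from $p$ by replacing each block $(q,v,A)$ by a sequence
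\begin{equation}\label{eq:ext}
(r_{0},v_{0},B_{0}),\ldots,(r_{m},v_{m},B_{m})
\end{equation}
such that $v_{m}=v$, $r_{0}\supset q$, $B_{k}\subset A$ for $k\leq m$, and $(v_{k},r_{k+1})\in A$ for $k<m$. The extension is \textit{direct} iff $m=0$ for every block.

\item $\R(w):=\R(\ome_{1},w)$.
\end{enumerate}}
\end{definition}

The relation $\leq$ is transitive because the sets $A$ are open. The weakest condition $1_{w}$ has the single block $(\emptyset,w,Pt_{\alp})$, and $|\R(\mu,w)|\leq 2^{\alp}$.

The \textit{stem} $t\in V_{\alp}$ of a condition consists of its blocks with $i<n$, followed by $q_{n}$. The condition is then written $(t,A_{n})$. A \textit{shrinking} of $t$ is a stem obtained by decreasing only the sets $A_{i}$ in $t$. By $t\cat(v,B,r)$ we denote the stem obtained by replacing the final entry $q_{n}$ of $t$ by $(q_{n},v,B),r$. Use of this notation includes the assertion that the result is a stem, and in particular that $t\in V_{\kap_{v}}$.

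For a sentence $\vphi$ of the forcing language let
\[
S(\vphi):=\{t:\exists A\,[(t,A)\Vdash\vphi]\}.
\]
This set is closed under shrinking and under strengthening the final entry.

\begin{proposition}\label{prp:basic}
\begin{enumerate}
\item\label{prp:basic.1} Let $(q,v,B)$ be a block of $p$, and $\sig<lh(v)$. Then $v(\sig)$-almost every point $(v',r')$ can be {\rm inserted} below $v$: replacing the block by $(q,v',B|v'),(r',v,B)$ gives an extension of $p$.
\item\label{prp:basic.2} Let $p=p_{0}\cat p_{1}$, where the last block of $p_{0}$ carries $v\neq w$. Then $\R(\mu,w)$ below $p$ is isomorphic to $\R(\mu,v)\times\R(\mu_{\kap_{v}},w)$ below $(p_{0},p_{1})$.
\item\label{prp:basic.3} Suppose $(t,A_{t})\Vdash\vphi_{t}$ for each $t$ in a set of stems, and let $A^{*}$ be the diagonal intersection of the $A_{t}$. Then $(t,A^{*})\Vdash\vphi_{t}$ for each such $t$.
\end{enumerate}
\end{proposition}
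\bprf
\ref{prp:basic}.\ref{prp:basic.1} follows from (M1) and (M3), and \ref{prp:basic}.\ref{prp:basic.2} from the definition.

For \ref{prp:basic}.\ref{prp:basic.3} consider an extension of $(t,A^{*})$ in which the last block is replaced by (\ref{eq:ext}). Since $t\in V_{\kap_{v_{0}}}$, the points $(v_{k},r_{k+1})$ lie in $A_{t}$. Remove from each $B_{k}$ the points $(v',r')$ with $t\notin V_{\kap_{v'}}$. The resulting condition extends $(t,A_{t})$.
\eprf

\subsection{The Prikry property and cardinals}

\begin{lemma}\label{lem:amalg}{\rm (Amalgamation)}\\
Let $t$ be a stem and $\tau<lh(w)$. Suppose that for $w(\tau)$-almost all $(v,r)$ there is a $B$ with $t\cat(v,B,r)\in S(\vphi)$. Then $t\in S(\vphi)$.
\end{lemma}
\bprf
By (M2) and (M3) there is a single open $B\in F(w\rst\tau)$ such that the open set
\[
X:=\{(v,r):t\cat(v,B|v,r)\in S(\vphi)\}
\]
is in $w(\tau)$. The open set $Y:=\{(v,r)\in B:B|v\in F(v)\}$ is in $w(\sig)$ for $\sig<\tau$, and the open set $X^{+}$ is in $w(\sig)$ for $\sig>\tau$. By Proposition \ref{prp:basic}.\ref{prp:basic.3} choose $A^{*}$ such that $(t',A^{*})\Vdash\vphi$ for all $t'\in S(\vphi)$. Then $A:=A^{*}\cap(Y\cup X\cup X^{+})\in F(w)$. We claim that $(t,A)\Vdash\vphi$.

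Consider an extension of $(t,A)$ in which the last block is replaced by (\ref{eq:ext}). Let $k$ be least such that $k=m$ or $(v_{k},r_{k+1})\notin Y$. If $k=m$ or $(v_{k},r_{k+1})\in X^{+}$, then a point of $X$ can be inserted below $v_{k}$. So, extending if necessary, we may assume that $k<m$, $(v_{k},r_{k+1})\in X$, and $(v_{i},r_{i+1})\in Y$ for $i<k$.

Now $B|v_{i}\in F(v_{i})$ for all $i\leq k$. Replace $B_{i}$ by $B_{i}\cap B$ for these $i$. The resulting condition extends $(t\cat(v_{k},B|v_{k},r_{k+1}),A^{*})$, and hence forces $\vphi$.
\eprf

\begin{lemma}\label{lem:prikry}{\rm (Prikry property)}\\
Each condition with one block has a direct extension deciding $\vphi$.
\end{lemma}
\bprf
Let the block be $(q,w,A)$. Call a stem \textit{neutral} iff no shrinking of it is in $S(\vphi)\cup S(\lnot\vphi)$. For a neutral $t$, let $X_{t}$ be the open set of points $(v,r)$ such that some stem $t\cat(v,B,r)$ is not neutral.

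Suppose $X_{t}\in w(\tau)$. As $t$ has fewer than $\alp$ shrinkings, there are one shrinking $t'$ and one $\psi\in\{\vphi,\lnot\vphi\}$ to which Lemma \ref{lem:amalg} applies. Then $t'\in S(\psi)$, a contradiction. Therefore $X_{t}^{\perp}\in F(w)$ by Proposition \ref{prp:ms}.\ref{prp:ms.2}.

Let $A'$ be the intersection of $A$ with the diagonal intersection of the sets $X_{t}^{\perp}$. Take an extension (\ref{eq:ext}) of $(q,w,A')$ deciding $\vphi$. Put $t_{0}=\la r_{0}\ra$ and $t_{k+1}=t_{k}\cat(v_{k},B_{k},r_{k+1})$. If $t_{k}$ is neutral, then $(v_{k},r_{k+1})\in X_{t_{k}}^{\perp}$, and so $t_{k+1}$ is neutral. Since $t_{m}$ is not neutral, neither is $t_{0}$. Thus $(r_{0},w,A'')$ decides $\vphi$ for some $A''\subset A$.
\eprf

\begin{cor}\label{cor:reduce}
Let $P$ be a poset, $|P|<\mu$ and $\del<\mu$. Let $\dot{x}$ be a $P\times\R(\mu,w)$-name for a subset of $\del$. Each $p\in\R(\mu,w)$ has a direct extension $p'$ such that $(1,p')\Vdash\dot{x}=\dot{y}$ for some $P$-name $\dot{y}$.
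\end{cor}
\bprf
Suppose first that $p$ has one block. Direct extension on such conditions is ${<}\mu$-closed. So by Lemma \ref{lem:prikry} one direct extension decides all the sentences `$a\Vdash_{P}\xi\in\dot{x}$' for $a\in P$ and $\xi<\del$. These decisions define $\dot{y}$.

If $p$ has more blocks, factor off the last one by Proposition \ref{prp:basic}.\ref{prp:basic.2}. Apply the first case to it, with $P$ replaced by the product of $P$ and the lower factor. Then proceed by induction on the number of blocks.
\eprf

For a generic $G\subset\R(w)$ put
\[
C:=\{\kap_{v}: v\neq w \mbox{ occurs in a condition in } G\}.
\]
For $\gam\in C$ let $v_{\gam}$ be the unique such $v$ on $\gam$. Let $G_{\gam}$ be the generic filter on $\R(v_{\gam})$ given by Proposition \ref{prp:basic}.\ref{prp:basic.2}. The set defined in the same way from $G_{\gam}$ is $C\cap\gam$.

\begin{lemma}\label{lem:cardinals}
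Let $lh(w)>0$. The following hold in $V[G]$.
\begin{enumerate}
\item\label{lem:cardinals.1} $C$ is club in $\alp$, and $\gam\in C$ is in $C'$ iff $lh(v_{\gam})>0$.
\item\label{lem:cardinals.2} For $\gam\in C$, every subset of $\gam$ belongs to $V[G_{\gam}]$.
\item\label{lem:cardinals.3} For $\gam\in C$, $\gam^{*}$ is a regular cardinal above $2^{|\gam|}$.
\item\label{lem:cardinals.4} The uncountable limit cardinals $\leq\alp$ are the members of $C'\cup\{\alp\}$, and they are strong limit cardinals.
\end{enumerate}
\end{lemma}
\bprf
\ref{lem:cardinals}.\ref{lem:cardinals.1}. By inserting points we see that $C$ is unbounded in $\alp$, and in each $\gam\in C$ with $lh(v_{\gam})>0$. If $lh(v_{\gam})=0$, then a condition in $G$ has a block $(q,v_{\gam},\emptyset)$, and $C$ is bounded in $\gam$.

Let $\del<\alp$ be a limit ordinal outside $C$. By density, $G$ has a condition whose first block $(q,v,B)$ with $\kap_{v}>\del$ satisfies $\kap_{v'}>\del$ for all $(v',r')\in B$. Hence $C$ is bounded in $\del$.
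\\

\noindent
\ref{lem:cardinals}.\ref{lem:cardinals.2}. Use Proposition \ref{prp:basic}.\ref{prp:basic.2} and Corollary \ref{cor:reduce} with $|\R(v_{\gam})|\leq 2^{\gam}<\mu_{\gam}$.
\\

\noindent
\ref{lem:cardinals}.\ref{lem:cardinals.3}. Let $\bet=\gam^{*}$. Then $lh(v_{\bet})=0$, and $V[G_{\bet}]$ is a generic extension by $\R(v_{\gam})\times\Col(\mu_{\gam},{<}\bet)$. This poset is $\bet$-c.c., and its first factor is smaller than $\bet$, which is inaccessible in $V$. Now apply \ref{lem:cardinals}.\ref{lem:cardinals.2} to $\bet$ and to $\gam$.
\\

\noindent
\ref{lem:cardinals}.\ref{lem:cardinals.4}. The collapse just mentioned leaves only finitely many cardinals in $(\gam,\gam^{*}]$. The same holds for $(\ome,\min C]$. The assertion follows from this and \ref{lem:cardinals}.\ref{lem:cardinals.3}.
\eprf

\subsection{Bounding the generic club}

In this subsection $lh(w)>0$, and we force with $\R(w)$. For a point $(v,r)$, let $t_{v,r}$ be the stem consisting of the block of $1_{v}$ followed by $r$.

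\begin{proposition}\label{prp:tail}
Let $\vphi(\gam)$ be a formula of the forcing language such that
\[
X:=\{(v,r):t_{v,r}\in S(\vphi(\kap_{v}))\}\in F(w).
\]
Then $1_{w}$ forces that $\vphi(\gam)$ holds for all sufficiently large $\gam\in C$.
\end{proposition}
\bprf
$X$ is open. Choose $A^{*}$ such that $(t_{v,r},A^{*})\Vdash\vphi(\kap_{v})$ for all $(v,r)\in X$. A generic $G$ contains some $(s,A)$ with $A\subset X\cap A^{*}$. Let $\gam\in C$ with $s\in V_{\gam}$. Take $p\in G$ below $(s,A)$ in which $v=v_{\gam}$ occurs, and let $r$ be the collapsing condition in the next block. Then $(v,r)\in X$ and $p\leq(t_{v,r},A^{*})$.
\eprf

\begin{lemma}\label{lem:onefunction}
Suppose $1_{w}\Vdash\dot{f}\in\Pi_{\alp}$. Then there is an $h:\alp\to\alp$ in $V$ such that $1_{w}\Vdash\dot{f}<^{*}h$.
\end{lemma}
\bprf
Fix a measure sequence $v$ on some $\gam<\alp$, and put $t=t_{v,\emptyset}$. Consider a measure sequence $v'$ of length $0$ on some $\bet\in(\gam,\alp)$. Below $(t\cat(v',\emptyset,\emptyset),Pt_{\alp})$ the forcing is $P\times\R(\mu_{\bet},w)$, where
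\[
P=\R(v)\times\Col(\mu_{\gam},{<}\bet),
\]
and $\dot{f}(\gam)<\gam^{*}=\bet$ is forced. $P$ has size $\bet$ and is $\bet$-c.c., so every $P$-name for an ordinal below $\bet$ is forced to be less than a fixed $\eta<\bet$. By Corollary \ref{cor:reduce} the set of $r'$ such that
\begin{equation}\label{eq:eta}
\exists\eta<\kap_{v'}\,[\,t\cat(v',\emptyset,r')\in S(\dot{f}(\gam)<\eta)\,]
\end{equation}
is therefore dense and open in $\Col(\mu_{\bet},{<}\alp)$.

By (M1) and Proposition \ref{prp:ms}.\ref{prp:ms.3}, (\ref{eq:eta}) holds for $w(0)$-almost all $(v',r')$. By Proposition \ref{prp:ms}.\ref{prp:ms.1} a single $\eta=\eta_{v}<\alp$ works almost everywhere. Lemma \ref{lem:amalg} gives $t_{v,\emptyset}\in S(\dot{f}(\gam)<\eta_{v})$.

Let $h(\gam):=\sup\{\eta_{v}:\kap_{v}=\gam\}<\alp$. Then $t_{v,r}\in S(\dot{f}(\kap_{v})<h(\kap_{v}))$ for every point $(v,r)$, and Proposition \ref{prp:tail} applies.
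\eprf

The next lemma is where $lh(w)<\bb_{\alp}$ is used.

\begin{lemma}\label{lem:bounding}{\rm (Bounding)}
$1_{w}$ forces that $C$ is bounding.
\end{lemma}
\bprf
In view of Lemma \ref{lem:cardinals}.\ref{lem:cardinals.3} we only have to find bounds. Suppose $1_{w}$ forces that $\dot{f}_{\bet}\in\Pi_{\bet}$ for all $\bet\in C'$.

Let $v$ be a measure sequence of positive length on $\bet<\alp$. An element of $\Pi_{\bet}$ is coded by a subset of $\bet$. By Corollary \ref{cor:reduce}, for densely many $r$ there is an $\R(v)$-name $\dot{y}$ with $t_{v,r}\in S(\dot{f}_{\bet}=\dot{y})$. Then $1_{v}\Vdash\dot{y}\in\Pi_{\bet}$, and Lemma \ref{lem:onefunction} applies to $v$ and $\dot{y}$.

Write $\vphi(\bet,h)$ for `if $\bet\in C'$, then $\dot{f}_{\bet}<^{*}h$'. We have shown that for a dense open set of points $(v,r)$ there is an $h_{v,r}:\kap_{v}\to\kap_{v}$ such that
\[
t_{v,r}\in S(\vphi(\kap_{v},h_{v,r})).
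\]
When $lh(v)=0$, any function will do. By (M1) and (M2), for each $\tau<lh(w)$ there is an $h_{\tau}:\alp\to\alp$ such that $h_{v,r}=h_{\tau}\rst\kap_{v}$ for $w(\tau)$-almost all $(v,r)$.

Since $lh(w)\leq\alp^{++}<\bb_{\alp}$, some $g:\alp\to\alp$ eventually dominates every $h_{\tau}$. For each $\tau$ and $w(\tau)$-almost all $(v,r)$, $h_{v,r}$ is below $g$ on a final segment of $\kap_{v}$, and so $t_{v,r}\in S(\vphi(\kap_{v},g))$. By Proposition \ref{prp:tail} it is forced that $\dot{f}_{\bet}<^{*}g$ for all sufficiently large $\bet\in C'$.

Finally every $t_{v,r}$ is in $S(g(\kap_{v})<\kap_{v}^{*})$, as witnessed by $\{(v',r'):\kap_{v'}>g(\kap_{v})\}$. Hence $g(\gam)<\gam^{*}$ for all sufficiently large $\gam\in C$. Changing $g\rst C$ on a bounded set gives a bound in $\Pi_{\alp}$.
\eprf

\subsection{Preserving regularity and reflecting stationary sets}

A set $S$ of stems is \textit{dense for} $w$ iff each condition in $\R(w)$ has an extension whose stem is in $S$. Note that $\R(w)$ and $\R(w\rst\tau)$ have the same stems. For $\kap_{v}<\alp$, the stems of $\R(v)$ are the stems of $\R(w)$ which lie in $V_{\kap_{v}}$.

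\begin{lemma}\label{lem:transfer}
Suppose $\cf(lh(w))>\alp$. Let $S$ be dense for $w$ and closed under shrinking. Then $S$ is dense for $w\rst\tau$ for all sufficiently large $\tau<lh(w)$.
\end{lemma}
\bprf
Let $N_{\tau}$ be the set of stems $t$ such that some condition $(t,B)\in\R(w\rst\tau)$ has no extension with stem in $S$. Whether $t'$ is the stem of an extension of $(t,B)$ depends only on $t'$, $t$ and $B$. So $N_{\tau}$ decreases as $\tau$ increases. There are at most $\alp$ stems, and hence $N_{\tau}$ is eventually a fixed set $N$. We have $N\cap S=\emptyset$. Also $N$ is closed under extending the blocks of a stem as in (\ref{eq:ext}), and under strengthening its final entry. We must show $N=\emptyset$.

For $t\in N$ let $X_{t}$ be the open set of $(v,r)$ such that $t\cat(v,B',r)\in N$ for some $B'$. Given $\sig<lh(w)$, take $\tau>\sig$ with $N_{\tau}=N$, and a witness $B$ for $t\in N_{\tau}$. For $w(\sig)$-almost all $(v,r)$, the condition $(t\cat(v,B|v,r),B)$ extends $(t,B)$, and so its stem is in $N$. Thus $X_{t}\in F(w)$. Let $A$ be the diagonal intersection of the $X_{t}$.

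Suppose $s\in N$. Take an extension of $(s,A)$ with stem in $S$, in which the last block is replaced by (\ref{eq:ext}). Its stem is $t_{m}$, where $t_{0}$ is the part ending with $r_{0}$ and $t_{k+1}=t_{k}\cat(v_{k},B_{k},r_{k+1})$. We have $t_{0}\in N$.

If $t'\in N$ is a shrinking of $t_{k}$, then $(v_{k},r_{k+1})\in X_{t'}$. So $t'\cat(v_{k},B'\cap B_{k},r_{k+1})\in N$ for some $B'$, and this is a shrinking of $t_{k+1}$. By induction a shrinking of $t_{m}$ is in $N$. It is also in $S$, a contradiction.
\eprf

\begin{lemma}\label{lem:regular}
Suppose $\cf(lh(w))>\alp$, $1_{w}\Vdash\dot{f}:\alp\to\alp$, and $(s,A)\in\R(w)$. For all sufficiently large $\tau<lh(w)$ and $w(\tau)$-almost all $(v,r)$, some extension of $(s,A)$ with a stem of the form $s\cat(v,B,r)$ forces that $\kap_{v}$ is closed under $\dot{f}$.

In particular $\R(w)$ forces that $\alp$ is inaccessible.
\end{lemma}
\bprf
For $\xi<\alp$ let $S_{\xi}=\bigcup_{\eta<\alp}S(\dot{f}(\xi)=\eta)$. For $t\in S_{\xi}$ choose $A_{t,\xi}$ and $\eta(t,\xi)$ with $(t,A_{t,\xi})\Vdash\dot{f}(\xi)=\eta(t,\xi)$. Let $A^{*}$ be the intersection of $A$ with the diagonal intersection of the $A_{t,\xi}$.

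By Lemma \ref{lem:transfer}, for all large $\tau$ every $S_{\xi}$ is dense for $w\rst\tau$. Fix such a $\tau$. Then for $w(\tau)$-almost all $(v,r)$
\begin{equation}\label{eq:dense}
\forall\xi<\kap_{v}\,(S_{\xi}|v \mbox{ is dense for } v).
\end{equation}
Otherwise (M2), (M3) and Proposition \ref{prp:ms}.\ref{prp:ms.1} give one $\xi$ and one $(t,B)\in\R(w\rst\tau)$ such that, for almost all $(v,r)$, the condition $(t,B|v)\in\R(v)$ has no extension with stem in $S_{\xi}$. But $(t,B)$ has such an extension, and its stem lies in $V_{\kap_{v}}$ for almost all $(v,r)$.

Almost every $(v,r)$ satisfies (\ref{eq:dense}), can be inserted in $(s,A^{*})$ below $w$, and has $\eta(t,\xi)<\kap_{v}$ whenever $(t,\xi)\in V_{\kap_{v}}$. We check that for such a point $(s\cat(v,A^{*}|v,r),A^{*})$ is as required.

Let $\xi<\kap_{v}$, and let $p_{0}\cat p_{1}$ be an extension with $p_{0}\in\R(v)$. By (\ref{eq:dense}) we may assume that the stem $t$ of $p_{0}$ is in $S_{\xi}$. Then $p_{0}\cat p_{1}\leq(t,A^{*})$ and $(t,\xi)\in V_{\kap_{v}}$. From the sets in the block of $v$ and in $p_{1}$, remove the points $(v',r')$ with $(t,\xi)\notin V_{\kap_{v'}}$. The result extends $(t,A_{t,\xi})$, and so forces $\dot{f}(\xi)<\kap_{v}$.

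Thus in the extension each function $\alp\to\alp$ has unboundedly many closure points, and $\alp$ is regular. It is a strong limit cardinal by Lemma \ref{lem:cardinals}.\ref{lem:cardinals.4}.
\eprf

\begin{lemma}\label{lem:reflect}{\rm (Reflection)}\\
For the sequence $u$ of Lemma \ref{lem:u}, $\R(u)$ forces that $M_{0}(T)\cap\kap\neq\emptyset$ for every stationary $T\subset\kap$.
\end{lemma}
\bprf
Suppose $1_{u}$ forces that $\dot{T}$ is stationary in $\kap$. For a stem $t$ consider the open set
\[
X_{t}:=\{(v,r):\exists B\,[t\cat(v,B,r)\in S(\kap_{v}\in\dot{T})]\}.
\]
Let $E$ be the set of stems $t$ such that $X_{t}\in u(\tau)$ for cofinally many $\tau<\kap^{++}$. It is closed under shrinking.

First we show that $E$ is dense for $u$. Choose $\tau_{0}<\kap^{++}$ such that $X_{t}\notin u(\tau)$ whenever $t\notin E$ and $\tau\geq\tau_{0}$. The diagonal intersection $X$ of the sets $X_{t}^{\perp}$, $t\notin E$, is in $u(\tau)$ for $\tau\geq\tau_{0}$. Let $Y=Y_{\tau_{0}}$ be as in Lemma \ref{lem:u}. By Proposition \ref{prp:ms}.\ref{prp:ms.4} the open set $X\cup(Pt_{\kap}\setminus Y^{+})$ is in $F(u)$.

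By Corollary \ref{cor:reduce} there is a dense open set $W$ of points $(v,r)$ for which we can choose $A_{v,r}$ and an $\R(v)$-name $\dot{y}_{v,r}$ with
\[
(t_{v,r},A_{v,r})\Vdash\dot{T}\cap(\kap_{v}+1)=\dot{y}_{v,r}.
\]
Given a condition $(s,A)$, let $A'$ be the intersection of $A$, $W$, $X\cup(Pt_{\kap}\setminus Y^{+})$ and the diagonal intersection of the $A_{v,r}$. Let $G\ni(s,A')$ be generic.

The set $\{\del\in C:(v_{\del},\emptyset)\in Y\}$ is unbounded in $\kap$. Let $\gam\in\dot{T}^{G}$ be a limit point of it with $s\in V_{\gam}$. Take $p\in G$ below $(s,A')$ in which $v=v_{\gam}$ occurs, and let $r$ be the collapsing condition in the next block. Then $(v,r)\in A'$. Also $(v,r)\in Y^{+}$: otherwise $Pt_{\gam}\setminus Y$ would be an open set in $F(v)$, and by density the above set would be bounded in $\gam$. Hence $(v,r)\in X$.

Since $p\leq(t_{v,r},A')$, some $(t,B)\in G_{\gam}$ extending the lower part of $p$ forces $\gam\in\dot{y}_{v,r}$. Then $(v,r)\in X_{t}$. As $t\in V_{\gam}$ and $(v,r)\in X$, we get $t\in E$. Since $(t,A)\leq(s,A)$, the set $E$ is dense for $u$.

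By Lemma \ref{lem:transfer} and the regularity of $\kap^{++}$, there is a $\tau<\kap^{++}$ of cofinality $\kap^{+}$ such that $E$ is dense for $u\rst\tau$, and for each $t\in E$ we have $X_{t}\in u(\sig)$ for cofinally many $\sig<\tau$. By (\ref{eq:u}), $u(\tau)$-almost every $(v,r)$ has the following properties.
\begin{enumerate}
\item[(a)] $\cf(lh(v))>\kap_{v}$, and $E|v$ is dense for $v$.
\item[(b)] For each $t\in E|v$, $X_{t}|v\in v(\sig)$ for cofinally many $\sig<lh(v)$.
\end{enumerate}

Now let $(s,A)$ be any condition. Choose $A^{*}\subset A$ such that $(t',A^{*})\Vdash\kap_{v'}\in\dot{T}$ whenever $t'=t\cat(v',B',r')\in S(\kap_{v'}\in\dot{T})$. Insert in $(s,A^{*})$, below $u$, a point $(v,r)$ with (a) and (b). We claim that the resulting condition forces $\kap_{v}\in M_{0}(\dot{T})$.

By Lemmata \ref{lem:regular} and \ref{lem:cardinals}.\ref{lem:cardinals.2}, $\kap_{v}$ stays inaccessible, and each of its clubs has an $\R(v)$-name. Let $\dot{D}$ be an $\R(v)$-name for a club, and let $p_{0}\cat p_{1}$ be an extension with $p_{0}\in\R(v)$. By (a) we may assume that the stem $t$ of $p_{0}$ is in $E$.

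By (b) and Lemma \ref{lem:regular} for $v$, there is a $(v',r')\in X_{t}$ such that some $p_{0}'\leq p_{0}$ with stem $t'=t\cat(v',B',r')$ forces $\kap_{v'}\in\dot{D}$. Shrinking $B'$ we may assume $t'\in S(\kap_{v'}\in\dot{T})$. Then $p_{0}'\cat p_{1}\leq(t',A^{*})$, and so $p_{0}'\cat p_{1}$ forces $\kap_{v'}\in\dot{D}\cap\dot{T}$.
\eprf

\section{Theorems}\label{sect:thm}

We can now prove the main results.

\begin{theorem}\label{thm:1}
Let $\kap$ be a supercompact cardinal. There is a generic extension in which $\kap$ is inaccessible and the following hold.
\begin{enumerate}
\item\label{thm:1.1} Every weakly inaccessible $\alp\leq\kap$ is inaccessible, and there is no $\alp$-Suslin tree.
\item\label{thm:1.2} No $\alp\leq\kap$ is weakly compact.
\item\label{thm:1.3} $M_{0}(T)\cap\kap$ is stationary for every stationary $T\subset\kap$. In particular $\kap$ is $n$-Mahlo for each $n<\ome$.
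\end{enumerate}
\end{theorem}
\bprf
By R. Laver \cite{Laver} we may assume that $\kap$ remains supercompact after any ${<}\kap$-directed closed forcing. Add a Cohen subset of $\kap^{+}$ to get $2^{\kap}=\kap^{+}$. Then iterate $\kap$-Hechler forcing $\kap^{+3}$ times with supports of size less than $\kap$. This iteration is ${<}\kap$-directed closed and $\kap^{+}$-c.c., and it forces $\bb_{\kap}=2^{\kap}=\kap^{+3}$, cf. \cite{CS}. Call the resulting model $V$.

Take $u$ from Lemma \ref{lem:u} and a generic $G\subset\R(u)$. By Lemma \ref{lem:regular}, $\kap$ is inaccessible in $V[G]$. Put $v_{\kap}=u$ and $G_{\kap}=G$.
\\

\noindent
\ref{thm:1}.\ref{thm:1.1} and \ref{thm:1}.\ref{thm:1.2}. Let $\alp\leq\kap$ be weakly inaccessible in $V[G]$. By Lemma \ref{lem:cardinals}, $\alp\in C'\cup\{\kap\}$, $\alp$ is inaccessible, and $lh(v_{\alp})>0$. By Lemma \ref{lem:bounding} for $v_{\alp}$, the club $C\cap\alp$ is bounding in $V[G_{\alp}]$. By Lemmata \ref{lem:suslin} and \ref{lem:notwc}, in $V[G_{\alp}]$ there is no $\alp$-Suslin tree and $\alp$ is not weakly compact. Both facts persist to $V[G]$, which has the same subsets of $\alp$.
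\\

\noindent
\ref{thm:1}.\ref{thm:1.3}. Let $D\subset\kap$ be club. Lemma \ref{lem:reflect} gives a $\bet\in M_{0}(T\cap D)\cap\kap$, and then $\bet\in M_{0}(T)\cap D$. The last assertion follows by induction on $n$, starting with $T=\kap$.
\eprf

\begin{theorem}\label{thm:2}
If {\sf ZFC} with a supercompact cardinal is consistent, then so is {\sf ZFC} with each of the following.
\begin{enumerate}
\item For every $n<\ome$ there is a proper class of $n$-Mahlo cardinals, there is no weakly compact cardinal, and Suslin's hypothesis holds at every weakly inaccessible cardinal. In particular it holds at the least inaccessible cardinal and at the least Mahlo cardinal.
\item There is an inaccessible cardinal which satisfies both {\rm (2)} and {\rm (3)} of Theorem \ref{th:Jensen}, and is not $\Pi^{1}_{1}$-indescribable.
\end{enumerate}
\end{theorem}
\bprf
The second statement holds in the extension of Theorem \ref{thm:1}, as witnessed by $\kap$. The first holds in the rank initial segment $V_{\kap}$ of that extension, which is a model of {\sf ZFC} because $\kap$ is inaccessible.
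\eprf

\end{document}
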